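\documentclass[11pt]{article}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[parfill]{parskip}
\usepackage[small,bf]{caption}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{mydef}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\bX}{\mathbf{X}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}

\title{Selection with Shrinkage for Decision Lists:\\
Attribute-Efficient Learning in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A decision list with $k$ rules on $p$ binary features can be learned from
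about $s=k\ln p$ observations by a search that takes time $p^{O(k)}$. How fast
it can be learned from $\poly(s)$ observations is a long-standing problem. The
best known running time was $p^{k/\mathrm{polylog}(s)}$, and Klivans and
Servedio asked whether $p^{\sqrt k}$ is possible. We show that, for every fixed
$\delta>0$, $\poly(s)$ observations and time $p^{O(s^\delta)}$ suffice, for
every distribution of the features. This answers their question, with any
positive power of $k$ in place of $\sqrt k$, whenever $k$ is at least a fixed
positive power of $\ln p$. Our estimator combines subset
selection with shrinkage. It searches over a small number of features, and it
accounts for the many rare ones through a dense fit that is shrunk towards
uniform weights. The guarantee tolerates bounded label noise and extends to
decision trees. With another choice of tuning parameters, lists of any
polylogarithmic length are learned from $p^{o(1)}$ observations in time
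$p^{(\ln p)^{\delta}}$. Whether polynomial time and $\poly(s)$ observations can
be had together remains open.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\bX\in\{0,1\}^{n\times p}$ hold $p$ binary features of $n$ independent
observations, and let $\by\in\{-1,1\}^n$ hold their labels. We assume that one
feature is identically equal to one. Negations can be added as features, which
at most doubles~$p$. A \emph{decision list}~\cite{rivest} of length $k$ is a
classifier of the form
\begin{equation}\label{list}
f^*(\bx)=b_r,\qquad\text{where $r\in[k]$ is the smallest index with }x_{j(r)}=1 .
\end{equation}
Here $[k]=\{1,\dots,k\}$, $b_r\in\{-1,1\}$, and $j(k)$ is the constant feature.
It is a sparse linear classifier, because
$f^*(\bx)=\mathrm{sign}\big(\sum_r2^{-r}b_rx_{j(r)}\big)$. The model has
description length of order $s=k\ln p$, and a learning method is called
\emph{attribute-efficient} if it needs only $\poly(s)$ observations.

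Best subset selection is attribute-efficient, but it examines $p^{\Theta(k)}$
models. Rivest's greedy method~\cite{rivest} runs in polynomial time, but its
sample size bound is at least linear in~$p$. Methods that control the
$\ell_1$-norm of the coefficients, such as Winnow~\cite{littlestone}, also run
in polynomial time. They pay for the exponential range of the coefficients,
and their bound is $2^{O(k)}\ln p$. Blum~\cite{blum90} asked whether decision
lists can be learned attribute-efficiently in polynomial time; see
also~\cite{bhl,valiant}.

\noindent\textbf{How much of the search is necessary?}
Klivans and Servedio~\cite{ks} obtained time $p^{\tilde O(k^{1/3})}$ with
$2^{\tilde O(k^{1/3})}\ln p$ observations. As a first step towards Blum's
problem, they asked whether $\poly(k,\ln p)$ observations suffice in time
$p^{\sqrt k}$. Servedio, Tan and Thaler~\cite{stt} obtained time $p^{O(d)}$
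with $2^{\tilde O(\sqrt{k/d})}\ln p$ observations for $d\ge k^{1/3}$. They also
showed that the polynomial representations behind both results are close to
optimal. Their sample size is polynomial only if $d\ge k/\mathrm{polylog}(s)$.
To our knowledge, no attribute-efficient method has saved a fixed power of $k$
in the exponent of the exhaustive search.

We reduce the exponent to $O(s^\delta)$, for every fixed $\delta>0$.
Table~\ref{tab} compares the bounds.

\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
Method & Observations & Time\\
\midrule
Best subset selection & $O(s)$ & $p^{O(k)}$\\
Winnow \cite{littlestone} & $2^{O(k)}\ln p$ & $2^{O(k)}\poly(p)$\\
Klivans and Servedio \cite{ks} & $2^{\tilde O(k^{1/3})}\ln p$ & $p^{\tilde O(k^{1/3})}$\\
Servedio, Tan and Thaler \cite{stt}, $d\ge k^{1/3}$ & $2^{\tilde O(\sqrt{k/d})}\ln p$ & $p^{O(d)}$\\
\midrule
Corollary~\ref{cor:ae} & $s^{O(1)}$ & $p^{O(s^{\delta})}$\\
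Corollary~\ref{cor:qp} & $s^{O(k^\delta)}$ & $s^{O(k^\delta)}p^{O((\ln p)^\delta\ln k)}$\\
\bottomrule
\end{tabular}
\caption{Learning decision lists to a fixed accuracy under an arbitrary
distribution of the features. In the last two rows $\delta>0$ is arbitrary,
and the implied constants depend on~$\delta$.}\label{tab}
\end{table}

Our estimator resembles the proposal of Mazumder, Radchenko and
Dedieu~\cite{mrd} for linear regression. They observe that a search over
subsets is unreliable when the signal is weak, and they give selection and
shrinkage separate jobs within one estimator. In a decision list, the weak
signals are the rules that are rarely active. Each of them says little about
the labels, yet together they can hide a later rule. We do not try to select
them. We keep a dense, shrunken weight vector over all the features, and we set
aside the observations on which the corresponding fit is large. Selection is
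used to improve this vector. The saving arises because one selected feature
improves the weights of many rare rules at once.

Our results have three limitations. They do not resolve Blum's polynomial-time
question. They answer the question of~\cite{ks} for $k\ge(\ln p)^{a}$, where
$a>0$ is any constant, but not for $k=(\ln p)^{o(1)}$. Finally, they concern
independent observations, whereas the bounds of \cite{littlestone,ks,stt} also
hold in the online mistake-bound model.

Section~\ref{sec:method} defines the estimator and the algorithms that compute
it. Section~\ref{sec:theory} states its error bounds and their consequences.
Section~\ref{sec:related} discusses earlier work. All the proofs are in the
Supplementary Material.

\section{Methodological Framework}\label{sec:method}

We assume $k\ge2$ and $n,p\ge3$. We write $T_j=\{i\in[n]:x_{ij}=1\}$ for the
rows on which feature $j$ is active. A \emph{cell of width $W$} is a
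conjunction of at most $W$ conditions of the form $x_j=0$ or $x_j=1$. When we
intersect a cell with a set of rows, we identify it with the rows that satisfy
it.

The method has a target accuracy $\eps\in(0,1]$ and two integer tuning
parameters $g,h\ge1$. Let $B$ be the smallest power of $4$ that is at least
$16\,\eps^{-1}k\ln p\,\ln n$, and set
\begin{equation}\label{params}
M=k^{1/h},\qquad \rho=\big\lceil(\ln p)^{1/g}\big\rceil,\qquad
\nu=21\cdot2^{g-1},\qquad Q=B^{2\nu^h}.
\end{equation}
The quantities $M$ and $\rho$ control the size of the search, and $Q$ controls
the sample size.

\subsection{The proposed estimator}\label{sec:est}

For each nonempty set of rows $C$ we construct a dictionary $\cD(C)$ of cells
that meet~$C$. The construction uses $\bX$ only. We choose a cell by the
criterion
\begin{equation}\label{crit}
\widehat S\ \in\ \arg\max_{S\in\cD(C)}\
\frac{\big|\sum_{i\in S\cap C}y_i\big|}{|S\cap C|+\lambda},
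\qquad\text{where}\quad\lambda=\frac{\eps^2n}{32\,Q}.
\end{equation}
The ratio is the magnitude of the ridge regression coefficient of the indicator
of~$S$. Without shrinkage, the search could favor tiny cells whose labels agree
by chance.

The estimator $\widehat f$ is a list of cells. We start from $C=[n]$. While
$|C|>\eps n/4$, we solve~\eqref{crit}, append the rule ``if
$\bx\in\widehat S$, predict the majority label on $\widehat S\cap C$'', and
delete the rows of $\widehat S$ from~$C$. The list ends with the default
prediction~$1$.

The dictionary is built in $h$ rounds. Each round refines a set of rows $C$ at
a tolerance $\theta\le1/B$. Within a round we use the notation
\begin{equation}\label{round}
u=\theta^{3\cdot2^{g-1}},\qquad m=u^6|C|,\qquad
\gamma_t=\theta^{3(2^t-1)},\qquad G_t=\rho^{\,g-1-t}\ln(1/u),
\end{equation}
for $0\le t\le g-1$. We call feature $j$ \emph{rare} in a set $D\subseteq C$ if
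$|T_j\cap D|<m$. For a probability vector $\bmu$ on $[p]$, the \emph{weight} of
$E\subseteq[p]$ is $\mu(E)=\sum_{j\in E}\mu_j$. A \emph{greedy hitting set} of
a family of nonempty sets is formed by repeatedly choosing an element that lies
in the largest number of sets not yet hit.

\subsection{Screening with a dense fit}

Our first algorithm removes the rows on which the rare features carry a large
total weight.

\begin{itemize}
\item[] \emph{\underline{Algorithm 1: Screening}}
\item[1.] Given $C$ and $\bmu$, set $D=C$.
\item[2.] For each $i\in D$, form the set
$\{j: j\text{ is rare in }D,\ x_{ij}=1\}$. Compute a greedy hitting set $H$ of
those sets whose weight is at least $u^2/2$. Delete $\bigcup_{j\in H}T_j$
from~$D$.
\item[3.] If the features that have just become rare in $D$ have weight at
least $u^2/2$, return to Step~2. Otherwise output $D$.
\end{itemize}

\begin{prop}\label{prop:screen}
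The output $D$ is the intersection of $C$ with a cell of width $u^{-5}$, and
$|D|\ge(1-u)|C|$. Moreover,
\begin{equation}\label{flat}
\sum_{j\text{ rare in }D}\mu_jx_{ij}\le u^2\qquad\text{for every }i\in D .
\end{equation}
\end{prop}

By \eqref{flat}, the rare features that overlap substantially with a given
small subset of $D$ have little weight. If many rules of $f^*$ are among them,
then naming that subset tells us something about all those rules.

\subsection{Selection from smaller pools}

Naming one of $p$ features multiplies the size of the search by $p$, which may
be far more than the information is worth. We therefore build pools
$\cJ_0,\cJ_1,\dots$ of features with decreasing bounds on their sizes. A
feature in a small pool is cheap to name.

\begin{itemize}
\item[] \emph{\underline{Algorithm 2: Pooling}}
\item[1.] Given $\bmu$ and the output $D$ of Algorithm~1, set
$\cJ_0=\{j:|T_j\cap D|\le m/\theta\}$ and $\cJ_1=\dots=\cJ_g=\emptyset$. Carry
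out Steps 2 and 3 for $t=0,\dots,g-1$.
\item[2.] For each $j\in\cJ_t$, initialize $R_{t,j}=T_j\cap D$. As $R_{t,j}$
changes, maintain the set
\[
E_{t,j}=\big\{j':\ j'\text{ is rare in }D,\ \
|T_{j'}\cap R_{t,j}|\ge\theta\gamma_tm/2\big\}.
\]
Call $j$ \emph{heavy} while $\mu(E_{t,j})>e^{-G_t}$.
\item[3.] While some $j\in\cJ_t$ is heavy, compute a greedy hitting set $H$ of
the sets $E_{t,j}$ with $j$ heavy, and add $H$ to $\cJ_{t+1}$. Then, for each
heavy $j$, choose one $j'\in H\cap E_{t,j}$ and delete $T_{j'}$ from $R_{t,j}$.
We call $j'$ a \emph{cut} of $(t,j)$.
\end{itemize}

From now on, $R_{t,j}$ and $E_{t,j}$ denote the final sets. Thus
\begin{equation}\label{light}
\mu(E_{t,j})\le e^{-G_t}\qquad\text{for all }0\le t\le g-1\text{ and }j\in\cJ_t .
\end{equation}

\begin{prop}\label{prop:pool}
(a) Each pair $(t,j)$ has at most $1/u$ cuts, and $|\cJ_t|\le e^{3\rho G_t}$
for $0\le t\le g-1$.

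(b) Let $j_0\in\cJ_0$ satisfy $|T_{j_0}\cap D|\ge m$. Then there are
$t\le g-1$ and $j_1\in\cJ_1,\dots,j_t\in\cJ_t$ for which the set
\begin{equation}\label{piece}
T_{j_0}\cap\dots\cap T_{j_t}\cap R_{t,j_t}
\end{equation}
has at least $\gamma_tm/2$ rows.
\end{prop}

\subsection{Shrinkage and the search tree}

We keep a score $z_j$ for each feature and compute the weights by the penalized
criterion
\begin{equation}\label{shrink}
\bmu=\arg\max_{\mu_j\ge0,\ \sum_j\mu_j=1}\
\Big\{\sum_jz_j\mu_j-\sum_j\mu_j\ln(p\mu_j)\Big\},
\qquad\text{that is,}\quad\mu_j\propto e^{z_j}.
\end{equation}
The scores come from selection. The penalty shrinks the weights towards the
uniform vector, so no feature is ever discarded.

\begin{itemize}
\item[] \emph{\underline{Algorithm 3: Refinement of $C$ at tolerance $\theta$}}
\item[1.] Explore a tree whose root has scores $z_j=0$ and cost $0$.
\item[2.] At each node, compute $\bmu$ from \eqref{shrink}, and run
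Algorithms~1 and~2, starting afresh from $C$. Output the sets $T_j\cap D$ for
$j\in[p]$. Also output the sets \eqref{piece} for all $t\le g-1$ and
$(j_0,\dots,j_t)\in\cJ_0\times\dots\times\cJ_t$. Omit empty sets.
\item[3.] For each $t\le g-1$ and $j\in\cJ_t$, form a child by adding $G_t/2$
to the scores of the features in $E_{t,j}$, and adding $G_t$ to the cost.
Explore the child if its cost is at most $4M\ln p$.
\end{itemize}

To build $\cD(C)$, set $\theta_\ell=B^{-\nu^{h-\ell}}$ for $0\le\ell\le h$.
Refine $C$ at tolerance $\theta_1$, refine every output at tolerance
$\theta_2$, and continue up to $\theta_h$. Each final output is the
intersection of $C$ with the cell formed by the conditions imposed along the
way. The dictionary $\cD(C)$ consists of these cells.

\section{Statistical Theory}\label{sec:theory}

In Section~\ref{sec:prelim} we show that the dictionary always contains a large
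cell on which $f^*$ is nearly constant. In Section~\ref{sec:main} we deduce the
error bound for $\widehat f$. In Section~\ref{sec:choice} we choose the tuning
parameters.

\subsection{Notation and preliminary results}\label{sec:prelim}

Let $f^*$ be as in \eqref{list}, and write $F_r=T_{j(r)}$. The results of this
subsection are deterministic and hold for every $\bX$.

\begin{mydef}
Rule $r$ \emph{governs} a set of rows $C$ if $C\subseteq F_r$. Its
\emph{rivals} at tolerance $\theta$ are the rules in
\[
A_\theta(C,r)=\{r'<r:\ |F_{r'}\cap C|>\theta|C|\}.
\]
\end{mydef}

If rule $r$ governs $C$ and has no rivals, then $f^*=b_r$ on all but a
$k\theta$ fraction of~$C$. Each round of refinement divides the number of
rivals by~$M$, at the price of a larger tolerance.

\begin{prop}\label{prop:refine}
Let $C\ne\emptyset$ and $\theta\le1/B$.

(a) Algorithm~3 explores at most $2p^{16\rho M}$ nodes and has at most
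$p^{16\rho M+g+2}$ outputs. Each output is the intersection of $C$ with a cell
of width $\theta^{-\nu}$.

(b) If rule $r$ governs $C$, then some output $C'$ is governed by a rule
$r'\le r$ and satisfies
\[
|C'|\ge\theta^{\nu}|C|\qquad\text{and}\qquad
|A_\theta(C',r')|\le|A_{\theta^\nu}(C,r)|/M .
\]
\end{prop}

\begin{thm}\label{thm:dict}
For every nonempty $C\subseteq[n]$, the dictionary $\cD(C)$ consists of at most
$p^{h(16\rho M+g+2)}$ cells of width~$Q$. For every decision list $f^*$ of
length $k$, it contains a cell $S$ such that $|S\cap C|\ge|C|/Q$ and $f^*$ is
constant on all but an $\eps/16$ fraction of the rows in $S\cap C$.
\end{thm}

There are $p^{O(Q)}$ cells of width $Q$, so choosing among them is
statistically cheap. Theorem~\ref{thm:dict} says that a much smaller, explicit
family of them serves all decision lists at once.

\subsection{Results for the proposed estimator}\label{sec:main}

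We assume that $(\bx_i,y_i)$, $i\in[n]$, are independent copies of a pair
$(\bx,y)$ that satisfies
\begin{equation}\label{model}
\PP\big(y\ne f^*(\bx)\,\big|\,\bx\big)\le\eta<1/2 .
\end{equation}
The distribution of $\bx$ is arbitrary. The noiseless problem of
Section~\ref{sec:intro} is the case $\eta=0$. We write
$\mathrm{err}(f)=\PP(f(\bx)\ne y)$.

\begin{thm}\label{thm:main}
Let $0<\eps\le1-2\eta$ and $c=16\nu^h$. If $n\ge(128\,c\,s/\eps)^{2c}$, then
\[
\mathrm{err}(\widehat f\,)\le\eta+\eps
\]
with probability at least $1-3e^{-\sqrt n}$. The estimator is computed
deterministically in time $p^{h(16\rho M+g+2)}\poly(n,p)$, where the degree of
the polynomial is universal.
\end{thm}

\begin{rem}
The estimator does not use the value of $\eta$. If equality holds in the first
inequality of \eqref{model}, then $\eta$ is the Bayes error, and
Theorem~\ref{thm:main} gives
$\PP(\widehat f(\bx)\ne f^*(\bx))\le\eps/(1-2\eta)$.
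\end{rem}

\subsection{Choice of $g$ and $h$}\label{sec:choice}

The implied constants below depend only on $\delta$ and $a$. By \emph{learning}
we mean the error and probability guarantee of Theorem~\ref{thm:main}. Keeping
$g$ and $h$ fixed gives our main conclusion.

\begin{cor}\label{cor:ae}
For every $\delta\in(0,1)$, decision lists of length $k$ can be learned from
$(s/\eps)^{O(1)}$ observations in time $p^{O(s^\delta)}\eps^{-O(1)}$. If
$k\ge(\ln p)^a$ for a fixed $a>0$, then they can be learned from
$(s/\eps)^{O(1)}$ observations in time $p^{O(k^\delta)}\eps^{-O(1)}$.
\end{cor}

\begin{rem}
Any $\delta<1/2$ answers the question of Klivans and Servedio~\cite{ks} in the
range $k\ge(\ln p)^a$. At time $p^{O(\sqrt k)}$, the bound of \cite{stt} is
$2^{\tilde O(k^{1/4})}\ln p$ observations.
\end{rem}

Letting $h$ grow with $k$ shrinks the search further.

\begin{cor}\label{cor:qp}
For every $\delta\in(0,1)$, decision lists of length $k$ can be learned from
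$n=(s/\eps)^{O(k^\delta)}$ observations in time
$p^{O((\ln p)^\delta\ln k)}\poly(n)$. If $\eps$ and $a$ are fixed and
$k\le(\ln p)^a$, then they can be learned from $p^{o(1)}$ observations in time
$p^{(\ln p)^\delta}$, for all large~$p$.
\end{cor}

\begin{rem}
For $k=(\ln p)^a$ with $a>3$, the bound of \cite{stt} falls below $p$ only when
$d$ is at least of order $(\ln p)^{a-2}$. In Corollary~\ref{cor:qp} the exponent
$\delta$ can be chosen independently of~$a$.
\end{rem}

\begin{cor}\label{cor:tree}
Suppose that $f^*$ in \eqref{model} is a binary decision tree with $k$ leaves,
whose nodes test single features. For every $\delta\in(0,1)$, it can be learned
from $(s/\eps)^{O(1)}$ observations in time $p^{O(s^\delta)}\eps^{-O(1)}$.
\end{cor}

\begin{rem}
The degree of the sample size polynomial in the first statement of
Corollary~\ref{cor:ae} is $2^{O(1/\delta^2)}$. We have not optimized the
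constants, and we make no claim about practical performance.
\end{rem}

\section{Related work and connections to existing methods}\label{sec:related}

The closest results are those of \cite{ks,stt}. Both represent the list as the
sign of a polynomial of low degree and small weight, and run Winnow on the
monomials. The lower bounds of \cite{beigel,stt} on the weight of such
polynomials limit this approach. They do not apply here, because our cells have
large width and are chosen by looking at~$\bX$. Attribute-efficient methods
that run in polynomial time are known for conjunctions~\cite{haussler}, for
lists whose outputs alternate a bounded number of times~\cite{dh,valiant,ne},
and under restrictions on the distribution of the features~\cite{ls}. It is
hard to find a nearly shortest consistent list over the original
features~\cite{hjlt}; our estimator is a list of cells. For decision trees,
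the method of \cite{eh} is faster than that of Corollary~\ref{cor:tree}, but
its sample size bound is $p^{O(\ln k)}$.

From \cite{mrd} we take the ridge shrinkage
in the criterion~\eqref{crit}. We do not use
the theorems of that paper, which concern least squares. In regression, too,
the shrinkage bounds deteriorate when the coefficients are large, and
\cite{kkmr,cms} address this by adapting the features to the design. Our
dictionary plays a similar role for decision lists.

Several of our tools are classical. The update \eqref{shrink} is the
multiplicative weights rule, as in~\cite{littlestone}. The idea of raising the
weight of a light set that must meet an unknown solution, in combination with
small hitting sets, is due to Clarkson~\cite{clarkson} and to Br\"onnimann and
Goodrich~\cite{bg}. Lemma~\ref{lem:hit} is the usual analysis of the greedy
cover~\cite{lovasz}. Building a list by peeling off regions goes back
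to~\cite{rivest}, and was used under the noise condition \eqref{model}
in~\cite{dgt}. The passage from training error to prediction error is Occam's
razor~\cite{behw}. Our contribution is the dichotomy behind
Proposition~\ref{prop:refine}: either a large cell has few rivals, or one cheap
selection raises the weights of many rules.

\newpage
\appendix
\section*{Supplementary Material}

We use the following consequences of \eqref{params}, \eqref{round} and
$\theta\le1/B$:
\begin{equation}\label{facts}
u\le\theta^3,\qquad \theta\le\frac1{16k},\qquad
\frac1u\ge\max\{9\ln n,\ 1+\ln p,\ 2g\},\qquad u^7=\theta^\nu,\qquad G_t\ge1 .
\end{equation}
Also, $\gamma_0=1$ and $\gamma_{t+1}=\theta^3\gamma_t^2$. For $t\le g-1$ we have
$\theta^3\gamma_t=\theta^{3\cdot2^t}\ge u$, and hence
\begin{equation}\label{cuts}
\frac{2}{\theta^2\gamma_t}\le\frac{2\theta}{u}\le\frac1u .
\end{equation}

\section{Proofs of the results in Section~\ref{sec:method}}

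\begin{lem}\label{lem:hit}
If each of $q\ge1$ subsets of $[p]$ has weight at least $\tau>0$, then a greedy
hitting set has at most $1+\tau^{-1}\ln q$ elements. Each element belongs to
one of the subsets.
\end{lem}

\begin{proof}
An element drawn from $\bmu$ lies, on average, in at least a $\tau$ fraction of
the sets not yet hit. The greedy choice does at least as well. After $v$ steps,
at most $qe^{-\tau v}$ sets remain, and this is less than one when
$v>\tau^{-1}\ln q$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:screen}}

The set $D$ only shrinks, so a rare feature stays rare. Every pass through
Step~2, except the last, adds at least $u^2/2$ to the weight of the rare
features. Hence there are at most $1+2u^{-2}\le3u^{-2}$ passes. By
Lemma~\ref{lem:hit}, each pass uses at most $1+2u^{-2}\ln n\le3u^{-2}\ln n$
features. The total is at most $9u^{-4}\ln n\le u^{-5}$, which gives the bound
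on the width. Each of these features is rare when it is used, so at most
$u^{-5}m=u|C|$ rows are deleted.

Let $i$ belong to the final set $D$. The features that are active on row $i$
and were rare at the start of the last pass have weight less than $u^2/2$,
since otherwise $i$ would have been deleted. The features that became rare
during that pass have weight less than $u^2/2$, by Step~3. Adding the two
bounds gives~\eqref{flat}. \qed

\subsection{Proof of Proposition~\ref{prop:pool}}

(a) The members of $\cJ_t$ with $t\ge1$ are rare in $D$. Thus
$|T_j\cap D|\le m/\theta$ for every member of every pool. A cut deletes at
least $\theta\gamma_tm/2$ rows from $R_{t,j}$. Hence $(t,j)$ has at most
$2/(\theta^2\gamma_t)$ cuts, which is at most $1/u$ by~\eqref{cuts}.

Next, $\ln|\cJ_0|\le\ln p\le\rho^g\le\rho G_0$. A feature that is not heavy
receives no further cut, so it never becomes heavy again. A feature that is
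heavy in the last pass through Step~3 has therefore been cut in every pass, and
there are at most $1/u$ passes for each $t$. For $t\le g-2$,
Lemma~\ref{lem:hit} and \eqref{facts} give
\[
|\cJ_{t+1}|\le u^{-1}\big(1+e^{G_t}\ln p\big)\le u^{-2}e^{G_t}
\le e^{3G_t}=e^{3\rho G_{t+1}} .
\]

(b) We first show that there are no cuts at level $t=g-1$. Summing \eqref{flat}
over the rows of $R_{t,j}\subseteq D$, at any stage of the algorithm, we obtain
\[
\mu(E_{t,j})\,\frac{\theta\gamma_tm}{2}
\le\sum_{j'\text{ rare in }D}\mu_{j'}|T_{j'}\cap R_{t,j}|
\le u^2|R_{t,j}|\le\frac{u^2m}{\theta}.
\]
By \eqref{cuts}, $\mu(E_{t,j})\le u=e^{-G_{g-1}}$. So no feature is heavy at
that level.

Suppose that $j_0,\dots,j_t$ have been chosen so that
$P_t=D\cap T_{j_0}\cap\dots\cap T_{j_t}$ has at least $\gamma_tm$ rows. This
holds for $t=0$. If $|P_t\cap R_{t,j_t}|\ge\gamma_tm/2$, we are done.
Otherwise, the cuts of $(t,j_t)$ cover at least $\gamma_tm/2$ rows of $P_t$.
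There are at most $2/(\theta^2\gamma_t)$ cuts, so one of them, say
$j_{t+1}\in\cJ_{t+1}$, satisfies
\[
|P_t\cap T_{j_{t+1}}|\ge\theta^2\gamma_t^2m/4\ge\theta^3\gamma_t^2m=\gamma_{t+1}m .
\]
We continue with $t+1$. The process ends at level $g-1$ at the latest, because
that level has no cuts. \qed

\section{Proofs of the results in Section~\ref{sec:theory}}

\subsection{Proof of Proposition~\ref{prop:refine}}

(a) Give a node of cost $w$ the mass $e^{-4\rho w}$. By
Proposition~\ref{prop:pool}(a), the total mass of the children of a node,
divided by the mass of that node, is at most
\[
\sum_{t=0}^{g-1}|\cJ_t|\,e^{-4\rho G_t}\le\sum_{t=0}^{g-1}e^{-\rho G_t}
\le gu\le\frac12 .
\]
Hence the whole tree has mass at most $2$. An explored node has cost at most
$4M\ln p$, and so has mass at least $p^{-16\rho M}$. This gives the bound on the
number of nodes. Each node has at most $p+\sum_{t<g}p^{t+1}\le3p^g$ outputs, and
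$6\le p^2$, which gives the bound on the number of outputs. An output is
obtained from $C$ by at most $u^{-5}$ screening conditions, at most $g$
conditions of the form $x_j=1$, and at most $1/u$ cuts. The total is at most
$3u^{-5}\le u^{-7}=\theta^{-\nu}$.

(b) Write $A=A_{\theta^\nu}(C,r)$. We follow a path down the tree, starting at
the root.

\emph{Step 1: a dichotomy at each node.} Let $D$ be the screened set at the
current node. We have $D\subseteq C\subseteq F_r$ and $|D|\ge(1-u)|C|\ge m$, so
$j(r)$ is not rare in~$D$. Let $r'\le r$ be the first rule whose feature is not
rare in~$D$. The features of all the earlier rules are rare in~$D$.

Suppose that $|F_{r'}\cap D|>m/\theta$, and consider the output
$C'=F_{r'}\cap D$. It is governed by $r'$, and it has more than $u^7|C|$ rows.
Each earlier rule is active on fewer than $m<\theta|C'|$ of them. Thus $r'$ has
no rivals, and the conclusion holds.

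Otherwise, Proposition~\ref{prop:pool}(b) applies to $j_0=j(r')$. It gives an
output $C'\subseteq F_{r'}\cap R_{t,j_t}$ with
\[
|C'|\ge\frac{\gamma_tm}{2}\ge\frac{u^7|C|}{2\theta^3}\ge\frac{\theta^{\nu}|C|}{\theta}.
\]
Let $r''\in A_\theta(C',r')$. Then $r''<r$ and
$|F_{r''}\cap C|>\theta|C'|\ge\theta^\nu|C|$, so $r''\in A$. Also, $j(r'')$ is
rare in $D$ and $|F_{r''}\cap R_{t,j_t}|>\theta|C'|\ge\theta\gamma_tm/2$, so
$j(r'')\in E_{t,j_t}$. Consequently, either $C'$ satisfies the conclusion, or
\begin{equation}\label{many}
\big|\{r''\in A:\ j(r'')\in E_{t,j_t}\}\big|>|A|/M .
\end{equation}
In the second case $A\ne\emptyset$, and we move to the child indexed by
$(t,j_t)$.

\emph{Step 2: the path stays within the explored tree.} For the weight vector
$\bmu$ of a node, define
\[
\Psi=\frac1{|A|}\sum_{r''\in A}\ln\frac1{\mu_{j(r'')}} .
\]
This quantity is nonnegative for every probability vector, and it equals
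$\ln p$ at the root. When we move to the child, the normalizing sum
$\sum_je^{z_j}$ is multiplied by at most
\[
1+e^{G_t/2}\mu(E_{t,j_t})\le1+e^{-G_t/2}\le1+\sqrt u\le e^{\theta},
\]
where we used \eqref{light}. By \eqref{many}, the average of $z_{j(r'')}$ over
$r''\in A$ increases by at least $G_t/(2M)$. Since $G_t\ge1$ and
$\theta\le1/(4k)\le1/(4M)$, the move decreases $\Psi$ by at least
\[
\frac{G_t}{2M}-\theta\ge\frac{G_t}{4M}.
\]
By induction, a node of cost $w$ on our path satisfies
$0\le\Psi\le\ln p-w/(4M)$. Its cost is therefore at most $4M\ln p$, and it is
explored. Each move adds at least one to the cost, so the path must end. It can
end only at a node with an output that satisfies the conclusion. \qed

\subsection{Proof of Theorem~\ref{thm:dict}}

Note that $\theta_\ell^\nu=\theta_{\ell-1}$ and $\theta_h=1/B$, and that
\[
\sum_{\ell=0}^{h-1}\theta_\ell^{-1}\le\prod_{\ell=0}^{h-1}\theta_\ell^{-1}
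=B^{\nu+\nu^2+\dots+\nu^h}\le Q .
\]
The bounds on the number of cells and on their width follow from $h$
applications of Proposition~\ref{prop:refine}(a).

The last rule, $r_0=k$, governs $C_0=C$ and has at most $k-1$ rivals. By
Proposition~\ref{prop:refine}(b), for each $\ell\in[h]$ there is an output
$C_\ell$ of the refinement of $C_{\ell-1}$, governed by a rule $r_\ell$, with
\[
|C_\ell|\ge\theta_{\ell-1}|C_{\ell-1}|\qquad\text{and}\qquad
|A_{\theta_\ell}(C_\ell,r_\ell)|\le(k-1)/M^{\ell}.
\]
Thus $|C_h|\ge|C|/Q$. Since $M^h=k$, rule $r_h$ has no rivals in $C_h$. It
follows that $f^*=b_{r_h}$ on all but a $k/B\le\eps/16$ fraction of~$C_h$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

We have $B\le64s\ln n/\eps$ and $\ln n\le2c\,n^{1/(2c)}$. The assumption on $n$
therefore gives
\[
Q^8=B^c\le(128\,c\,s/\eps)^c\sqrt n\le n .
\]
We also use $Q\ge B^4$ and $B\ge32\eps^{-1}\ln p$.

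\emph{Step 1: two uniform bounds.} Let $\mathcal L$ be the collection of all
sequences of at most $Q^2+1$ cells of width $Q$, with a sign attached to each
cell. There are at most $(2p+1)^Q$ such cells, so
\[
\ln|\mathcal L|\le(Q^2+1)(Q+1)\ln(2p+1)\le8Q^3\ln p\le Q^4 .
\]
Each member of $\mathcal L$ defines a classifier, with default prediction~$1$.
Each nonempty member also defines the set $I$ of rows that satisfy its last
cell and none of its earlier cells. Consider the event that, for all members of
$\mathcal L$,
\begin{itemize}
\item[(i)] $\big|\sum_{i\in I}(y_i-\EE[y_i\,|\,\bx_i])\big|\le\lambda$, and
\item[(ii)] the error of the classifier exceeds its training error by at most
$\eps/2$.
\end{itemize}
We apply Hoeffding's inequality, conditionally on $\bX$ in the case of (i). We
have $\lambda^2/(2n)=\eps^4n/(2048Q^2)\ge n/Q^3$ and $\eps^2n/2\ge n/Q^3$. The
event therefore fails with probability at most
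\[
e^{Q^4}\big(2e^{-\lambda^2/(2n)}+e^{-\eps^2n/2}\big)
\le3e^{Q^4-n/Q^3}\le3e^{-n/(2Q^3)}\le3e^{-\sqrt n},
\]
where we used $n\ge Q^8$ and $Q\ge2$. We work on this event from now on.

\emph{Step 2: one application of \eqref{crit}.} Put $\zeta=1-2\eta\ge\eps$.
Suppose that at most $Q^2$ rules have been chosen and that $|C|>\eps n/4$. Let
$S$ be the cell from Theorem~\ref{thm:dict}, let $b$ be the prevailing value of
$f^*$ on $S\cap C$, and let $N=|S\cap C|$. Then
$N\ge\eps n/(4Q)=8\lambda/\eps$. We have $\EE[by_i\,|\,\bx_i]\ge\zeta$ when
$f^*(\bx_i)=b$, and $\EE[by_i\,|\,\bx_i]\ge-1$ otherwise. The set $S\cap C$ is
covered by~(i), so
\[
b\sum_{i\in S\cap C}y_i\ge\zeta N-2\cdot\frac{\eps N}{16}-\lambda
\ge\Big(\zeta-\frac\eps4\Big)N .
\]
The value of the criterion \eqref{crit} at $S$ is thus at least
$(\zeta-\eps/4)/(1+\eps/8)\ge\zeta-\eps/2$. Writing
$\widehat N=|\widehat S\cap C|$ for the selected cell, we obtain
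\[
\widehat N\ \ge\ \Big|\sum_{i\in\widehat S\cap C}y_i\Big|\ \ge\
\Big(\zeta-\frac\eps2\Big)\big(\widehat N+\lambda\big).
\]
This has two consequences. First, $\widehat N\ge\eps\lambda/2$. Second, the
majority label is wrong on at most
$(1-\zeta+\eps/2)\widehat N/2=(\eta+\eps/4)\widehat N$ rows of
$\widehat S\cap C$.

\emph{Step 3: conclusion.} Each step covered by Step~2 deletes at least
$\eps\lambda/2$ rows, and $2n/(\eps\lambda)=64Q/\eps^3\le Q^2$. By induction,
Step~2 covers every step, and $\widehat f$ is defined by a member of
$\mathcal L$. At most $\eps n/4$ rows receive the default prediction. The
training error is therefore at most $\eta+\eps/2$, and (ii) gives
$\mathrm{err}(\widehat f\,)\le\eta+\eps$.

For any data, each application of \eqref{crit} deletes at least one row, so at
most $n$ dictionaries are built. By Proposition~\ref{prop:refine}(a), each
requires at most $h\,p^{h(16\rho M+g+2)}$ nodes and as many outputs. Each pass
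of Algorithm~1 other than the last deletes a row, and so does each cut. Since
$g,h,k\le Q\le n$, every node and every output takes $\poly(n,p)$ time. The
numbers $e^{z_j}$ and $e^{G_t}$ are powers of two with polynomially many
digits, because $B$ is a power of~$4$. This proves the bound on the running
time. \qed

\subsection{Proof of Corollary~\ref{cor:ae}}

Take $g=h=\lceil1/\delta\rceil$ in Theorem~\ref{thm:main}. Then
$c=2^{O(1/\delta^2)}$ is a constant, and
$\rho M\le2(k\ln p)^{1/h}\le2s^\delta$. This gives the first statement. If
$k\ge(\ln p)^a$, then $s\le k^{1+1/a}$, and the second statement follows on
replacing $\delta$ by $\delta/(1+1/a)$. \qed

\subsection{Proof of Corollary~\ref{cor:qp}}

Take $g=\lceil1/\delta\rceil$ and $h=\lceil\delta\ln k/\ln\nu\rceil$. Then
$M\le\nu^{1/\delta}=O(1)$, $\rho\le2(\ln p)^\delta$ and $c\le16\nu k^\delta$.
Theorem~\ref{thm:main} gives the first statement. If $k\le(\ln p)^a$, apply it
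with $\delta'=\min\{\delta/2,\,1/(2a)\}$ in place of $\delta$. For fixed $\eps$
we get $\ln n=O(\sqrt{\ln p}\,\ln\ln p)$, and the exponent of $p$ in the
running time is $O((\ln p)^{\delta/2}\ln\ln p)$. \qed

\subsection{Proof of Corollary~\ref{cor:tree}}

We recall the conversion of a tree into a list from~\cite{blum92}. A binary
tree with $k\ge2$ leaves has a leaf at depth at most $\log_2k$. Take the path
to this leaf as the first rule. On all other inputs, the tree agrees with the
tree on $k-1$ leaves in which the parent of this leaf is replaced by the
sibling subtree. By induction, $f^*$ is a decision list of length $k$ whose
features are cells of width $\log_2k$, the last one being the empty
conjunction.

There are $p'\le(2p+1)^{\log_2k}$ such features, and $s'=k\ln p'=O(s\ln k)$.
Apply Corollary~\ref{cor:ae} to them, with $\delta/2$ in place of~$\delta$. The
sample size is $(s/\eps)^{O(1)}$, and the running time is
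$p^{O((s\ln k)^{\delta/2}\ln k)}\eps^{-O(1)}\le p^{O(s^\delta)}\eps^{-O(1)}$.
\qed

\end{document}
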